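\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Bochner--Riesz profile of Lipschitz domains]{Bochner--Riesz profile of Lipschitz domains and Lipschitz anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spectral multipliers, Bochner--Riesz means and eigenfunctions of the Dirichlet Laplacian on an arbitrary bounded Lipschitz domain in $\R^n$, and of anharmonic oscillators $-\Delta+V$ with a homogeneous Lipschitz potential. We show that the spectral cluster estimates proved by Smith and Sogge for smooth boundaries hold, with no loss, on every such domain. It follows that the critical Bochner--Riesz exponent of the domain is the Euclidean one for $p\ge8$ in the plane, for $p\ge5$ in dimension three and for $p\ge4$ in higher dimensions. In dimensions two, three and four we find, for every $p$, the best exponent valid for all Lipschitz domains. The proof uses no parametrix. It rests on a quadratic positivity property of the stress tensor.
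\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Summation of eigenfunction expansions in $L^p$ is a classical subject of harmonic analysis. For a nonnegative self-adjoint operator $\LL$ the Bochner--Riesz means of order $\alpha\ge0$ are
\[
\sigma^\alpha_\tau(\LL)=(1-\LL/\tau)_+^\alpha,\qquad \tau>0 .
\]
Let $\alpha_{cr}(p)$ be the infimum of the orders for which they are bounded on $L^p$ uniformly in $\tau$. As in \cite{CHS} we call this function the Bochner--Riesz profile of $\LL$. Throughout the paper we put
\[
\kappa=\Big|\frac12-\frac1p\Big| .
\]
In dimension $n$, Gaussian heat kernel bounds alone give $\alpha_{cr}(p)\le n\kappa$, see \cite{DOS}. Comparison with the flat Laplacian gives $\alpha_{cr}(p)\ge n\kappa-\frac12$, see \cite{KST}. Sogge \cite{So1,So2} showed that the lower bound is attained on smooth closed manifolds when $p\ge2(n+1)/(n-1)$.

In general the profile is not determined by the dimension. The harmonic oscillator on the line has the profile $\max\{0,\frac23\kappa-\frac16\}$, by the work of Askey, Wainger and Thangavelu \cite{AW,T}. Chen, Hebisch and Sikora \cite{CHS} found the same profile for $-\frac{d^2}{dx^2}+|x|$. They also stressed how few operators there are for which the gap between the two general bounds has been closed. Their potential is only Lipschitz, and their proof compensates for this by explicit calculations with the Airy function.

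In this paper we consider two classes of operators in dimension $n\ge2$ which have the same low regularity and no explicit structure.
\begin{itemize}
\item[(D)] $\LL=-\Delta$ with the Dirichlet condition on a bounded Lipschitz domain $\Omega\subset\R^n$, that is, a domain which is locally the region above a Lipschitz graph.
\item[(V)] $\LL=-\Delta+V$ on $\R^n$, where $V$ is positively homogeneous of degree $\beta\ge1$, and is positive and Lipschitz on the unit sphere.
\end{itemize}
Class (V) contains $-\Delta+\|x\|^\beta$ for every norm on $\R^n$. In particular it contains $-\Delta+|x|$ and $-\Delta+|x_1|+\dots+|x_n|$, the two natural multidimensional versions of the operator of \cite{CHS}. Class (D) consists of wells with infinitely steep walls and includes the limit $\beta=\infty$.

For smooth boundaries the cases $p=1,\infty$ were treated by Grieser \cite{Gr} and Sogge \cite{So3}. The basic result for other $p$ is due to Smith and Sogge \cite{SmS}. In our setting it reads as follows.

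\begin{proposition}\label{SS}
Let $\LL$ be the Dirichlet Laplacian on a bounded domain with smooth boundary. Suppose that $n=2$ and $p\ge8$, or $n=3$ and $p\ge5$, or $n\ge4$ and $p\ge4$. Then
\[
\|\one_{[\lambda,\lambda+1]}(\sqrt\LL)\|_{2\to p}\le C\lambda^{n\kappa-1/2},\qquad\lambda\ge1 .
\]
\end{proposition}

Sharp cluster estimates are also known for plane polygons \cite{BFM}, and in a range of $p$ for Lipschitz metrics on closed manifolds \cite{KoST}. Neither result covers Lipschitz domains. Flattening a Lipschitz boundary produces a metric which is merely bounded and measurable, and for such metrics the estimates fail in general \cite{Da}. We know of no earlier result for all Lipschitz domains, or for all convex ones, which improves on $\alpha_{cr}(p)\le n\kappa$. For Schr\"odinger operators, the Euclidean exponent is known when $p\ge2n/(n-2)$ for the harmonic oscillator and for similar potentials with bounded second derivatives \cite{Ka,KT,COSY}.

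To state our results we set
\[
\alpha_*(p)=\max\Big\{n\kappa-\frac12,\ \gamma\kappa\Big\},\qquad
\gamma=\begin{cases}\max\{\frac23(n-1),\,n-2\}&\text{in case (D)},\\[2pt]
\max\{\frac n2,\,n-2\}&\text{in case (V)}.\end{cases}
\]
The two expressions in the maximum agree at the following exponent $p_*\ge2$.
\[
\begin{array}{c|ccc}
p_*&n=2&n=3&n\ge4\\\hline
\text{(D)}&8&5&4\\
\text{(V)}&\infty&6&4
\end{array}
\]
We formulate the main result in terms of spectral multipliers.

\begin{theorem}\label{main}
Let $\LL$ belong to class {\rm(D)} or {\rm(V)}, let $1\le p\le\infty$ and let $s>\alpha_*(p)+\frac12$. Then
\[
\sup_{t>0}\|F(t\LL)\|_{p\to p}\le C\|F\|_{H^s}
\]
for all $F\in H^s(\R)$ with $\supp F\subset[1/2,1]$.
\end{theorem}

The corresponding statement on Bochner--Riesz means includes the optimality of the exponents.

\begin{theorem}\label{Riesz}
Let $\LL$ belong to class {\rm(D)} or {\rm(V)} and let $1\le p\le\infty$.
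\begin{enumerate}
\item The means $\sigma_\tau^\alpha(\LL)$ are uniformly bounded on $L^p$ if $\alpha>\alpha_*(p)$.
\item If $\max\{p,p'\}\ge p_*$, they are uniformly bounded on $L^p$ if and only if $\alpha>n\kappa-\frac12$.
\item For $n=2,3,4$ there is a bounded Lipschitz domain in $\R^n$ whose Dirichlet Laplacian satisfies, for all $1\le p\le\infty$,
\[
\alpha_{cr}(p)=\alpha_*(p)=\max\Big\{n\kappa-\frac12,\ \frac23(n-1)\kappa\Big\}.
\]
For $n=2$ the domain can be taken of class $C^1$.
\end{enumerate}
\end{theorem}

Thus for $n\le4$ the graph of $\alpha_*$ divides the $(1/p,\alpha)$ diagram into two regions. Above it the means are bounded on every Lipschitz domain. Below it they are unbounded on one fixed Lipschitz domain. The positive results rest on the following theorem, whose first part removes the smoothness assumption from Proposition \ref{SS}.

\begin{theorem}\label{cluster}
Let $\lambda\ge1$. In case {\rm(D)},
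\begin{equation}\label{clD}
\|\one_{[\lambda,\lambda+1]}(\sqrt\LL)\|_{2\to p}\le C\lambda^{\alpha_*(p)},\qquad2\le p\le\infty .
\end{equation}
For $n=2,3,4$ there is a convex domain on which the exponent is optimal for every $p$. In case {\rm(V)}, if $p>p_*$ or $p=\infty$, then
\[
\|\one_{[\lambda,\lambda+\lambda^{-2/\beta}]}(\sqrt\LL)\|_{2\to p}\le C\lambda^{n\kappa-1/2-1/\beta}.
\]
\end{theorem}

\begin{remark}
We do not claim that the branch $\gamma\kappa$ is optimal when $n\ge5$ or in case (V). The results of \cite{SmS} also cover the Neumann condition and smooth variable metrics, which we do not treat.
\end{remark}

Wave packets cannot be followed through reflections at a Lipschitz wall, and we make no attempt to follow them. The only information about the boundary that we use is that the total force which it exerts on a quasimode is bounded. This comes from Rellich's identity \cite{Re}, compare \cite{HT}. Testing the conservation of momentum against radial vector fields then gives a Morrey estimate of the type found by Perthame and Vega \cite{PeV}, and this settles $p=\infty$.

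To reach finite $p$ we test against a vector field built from the stress tensor itself. This step is inspired by the interaction Morawetz inequality of \cite{CKSTT}, by its use on domains by Planchon and Vega \cite{PlV}, and by Serre's work on positive tensors with controlled divergence \cite{Se}. The inequalities of \cite{CKSTT,PlV} concern the time dependent Schr\"odinger equation and lose a power of $\lambda$ when applied to spectral clusters. The stationary inequality of Lemma \ref{inter} has no loss, and it is the main new ingredient of the paper.

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Functions on a domain are extended by zero. We put $|D|=\sqrt{-\Delta}$ on $\R^n$, and $A:B=\sum A_{jk}B_{jk}$ for matrices.

Plan of the paper. In Section \ref{s2} we state a local estimate for quasimodes and derive the equations for the stress tensor. The estimate is proved in Section \ref{s3}. Section \ref{s4} contains the cluster estimates, and Section \ref{s5} the proof of Theorem \ref{main}. The necessary conditions and the proof of Theorem \ref{Riesz} are in Section \ref{s6}.

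\section{The stress tensor of a quasimode}\label{s2}

We work at frequency one, on a large spatial scale $R$. Put
\[
[u](x)=\|u\|_{L^2(B(x,1))},\qquad p_n=\max\Big\{4,\frac{2(n+2)}{n-1}\Big\}.
\]
Then $p_n$ is the exponent $p_*$ of case (D). If $2\le r\le p$ and $K$ is a bounded, exponentially decaying function, Young's inequality gives
\begin{equation}\label{amal}
\|[u]\|_p\lesssim\|u\|_r,\qquad\|K*|u|\|_p\lesssim\|[u]\|_p .
\end{equation}

\begin{proposition}\label{key}
Let $M,R\ge1$. Let $\Omega$ be either $\R^n$ or a set $\{x_n>h(x_1,\dots,x_{n-1})\}$, where $h$ has Lipschitz constant at most $M$. Let $W\colon\R^n\to[1/2,2]$ have Lipschitz constant at most $M/R$. Suppose that $u\in H^1_0(\Omega)$ is real, has bounded support, and that $f=-(\Delta+W)u\in L^2(\Omega)$. Then for $p_n\le p\le\infty$
\[
\|[u]\|_p\le C_{n,M}\big(R^{-1/2}\|u\|_2+R^{1/2}\|f\|_2\big).
\]
\end{proposition}

Only $W=1$ is needed in case (D). In this section and the next one we keep the assumptions of the proposition and normalize $u$ so that
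\begin{equation}\label{norm}
\|u\|_2^2\le R,\qquad\|f\|_2^2\le R^{-1}.
\end{equation}
Then $\|\nabla u\|_2^2=\int(Wu^2+uf)\lesssim R$. Constants depend only on $n$ and $M$.

\begin{lemma}\label{rellich}
Let $T=\nabla u\otimes\nabla u+\frac12(Wu^2-|\nabla u|^2)I$. The distribution $\dv T$ on $\R^n$ is a measure of total variation $O(1)$.
\end{lemma}

\begin{proof}
Write $T_0(u)=\nabla u\otimes\nabla u-\frac12|\nabla u|^2I$. We first show that
\begin{equation}\label{bdry}
\dv T_0(u)=\one_\Omega\,\Delta u\,\nabla u+b,\qquad
\|b\|\le\sqrt{1+M^2}\,\Big|\int_\Omega\Delta u\,\partial_nu\Big|,
\end{equation}
where $b$ is a measure. If $\Omega=\R^n$, this holds with $b=0$.

Suppose that $h$ is smooth with bounded second derivatives, and that $u\in H^2\cap H_0^1(\Omega)$. The divergence theorem gives the formula with $b=-\frac12|\partial_\nu u|^2\nu\,dS$, where $\nu$ is the outer normal. Since $T_0(u)\in L^1$, the integral of its divergence vanishes. The last component of this identity, together with $-\nu_n\ge(1+M^2)^{-1/2}$, gives the bound for $b$.

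In general, mollify and translate $h$ to obtain smooth functions $h_j\ge h$ of the above kind, with Lipschitz constant at most $M$, which converge to $h$ uniformly. Let $\Omega_j\subset\Omega$ be the corresponding domains, and let $u_j$ be the orthogonal projection of $u$ onto $H_0^1(\Omega_j)$ in $H^1$. Then $u_j\to u$ in $H^1$. Moreover $\Delta u_j=\Delta u+u_j-u$ in $\Omega_j$, so $u_j\in H^2(\Omega_j)$. Both $T_0(u_j)$ and $\one_{\Omega_j}\Delta u_j\nabla u_j$ converge in $L^1$, and \eqref{bdry} passes to the limit.

Using the equation for $u$ we obtain
\[
\dv T=-f\nabla u+\tfrac12u^2\nabla W+b,\qquad
\int_\Omega\Delta u\,\partial_nu=\int\big(-f\partial_nu+\tfrac12u^2\partial_nW\big).
\]
By \eqref{norm}, $f\nabla u$ and $u^2\nabla W$ have $L^1$ norm $O(1)$.
\end{proof}

We now average over a few wavelengths. Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on the unit ball and $\supp\hat\phi\subset\{|\xi|\le1/2\}$. Define
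\[
\rho=\phi*u^2,\quad\rho_W=\phi*(Wu^2),\quad S=\phi*(\nabla u\otimes\nabla u),\quad e=\phi*(uf).
\]
These are Schwartz functions, and each matrix $S(x)$ is symmetric and positive semidefinite. Also $[u]^2\le\rho$, $\rho_W\ge\rho/2$ and $\|\rho\|_1\lesssim R$.

\begin{lemma}\label{system}
There is a Schwartz vector field $Y$ such that
\begin{equation}\label{sys}
\tr S=\rho_W+e+\tfrac12\Delta\rho,\qquad\dv S=\tfrac14\nabla\Delta\rho+Y,
\end{equation}
and $\|Y\|_1+\|e\|_1+\|\nabla e\|_1\lesssim1$.
\end{lemma}

\begin{proof}
Test the equation against $\varphi u\in H_0^1(\Omega)$, where $\varphi\in C_c^\infty(\R^n)$. This gives $|\nabla u|^2=Wu^2+uf+\frac12\Delta u^2$ on all of $\R^n$, and hence the first identity. Therefore $\phi*T=S-(\frac14\Delta\rho+\frac12e)I$, and the second identity holds with $Y=\phi*\dv T+\frac12\nabla e$. The bounds follow from Lemma \ref{rellich} and $\|uf\|_1\le1$.
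\end{proof}

The domain plays no further role in the proof of Proposition \ref{key}.

\section{An interaction estimate}\label{s3}

We begin with the Morrey estimate.

\begin{lemma}\label{morrey}
For all $x\in\R^n$ and $r\ge1$,
\begin{equation}\label{mor}
\int\frac{\rho(y)}{(r+|x-y|)^3}\,dy\lesssim r^{-2}.
\end{equation}
The function $\rho$ and each of its derivatives are $O(1)$. If $K$ is smooth away from the origin and homogeneous of degree $-1$, then
\begin{equation}\label{homog}
\|K*\Delta\rho\|_\infty\le C_K .
\end{equation}
\end{lemma}

\begin{proof}
Let $a(y)=(r^2+|x-y|^2)^{1/2}$. Then $|\nabla a|\le1$, $\nabla^2a\ge r^2a^{-3}I$, and $|\Delta^2a|+|\Delta(r^2a^{-3})|\lesssim a^{-3}$. The second identity in \eqref{sys} gives
\[
\int r^2a^{-3}\tr S\le\int\nabla^2a:S=\frac14\int\rho\,\Delta^2a-\int\nabla a\cdot Y\le C\int a^{-3}\rho+C .
\]
By the first identity, the left side is at least $(\frac12r^2-C)\int a^{-3}\rho-C$. This proves \eqref{mor} for $r$ larger than a constant, and hence for all $r\ge1$.

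Since $\hat\rho$ is supported in a fixed ball, each derivative of $\rho$ is the convolution of $\rho$ with a fixed Schwartz function. It is therefore bounded by \eqref{mor}. For \eqref{homog}, split $K$ smoothly into an integrable part near the origin and a smooth part $K_1$. Then $|\Delta K_1(z)|\lesssim(1+|z|)^{-3}$, and \eqref{mor} applies again.
\end{proof}

The vector field against which we shall test \eqref{sys} is
\begin{equation}\label{Phi}
\Phi(x)=\int\frac{z\,\tr S(y)-S(y)z}{|z|^2}\,dy,\qquad z=x-y .
\end{equation}

\begin{lemma}\label{bounded}
We have $\|\Phi\|_\infty\lesssim1$.
\end{lemma}

\begin{proof}
Let $X$ be a vector field which is smooth away from the origin and homogeneous of degree zero. Since $n\ge2$, it belongs to $W^{1,1}_{\rm loc}$. By \eqref{sys} and \eqref{homog},
\begin{equation}\label{deg0}
\int\nabla X(z):S(y)\,dy=\sum_jX_j*Y_j(x)+\tfrac14(\dv X)*\Delta\rho(x)=O(1).
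\end{equation}
Put $\omega=z/|z|$. The choice $X=\omega$ shows that the nonnegative function $(\tr S-S\omega\cdot\omega)/|z|$ has integral $O(1)$. Next take $X=(v\cdot\omega)\omega$, where $v$ is a unit vector. Then
\[
|z|\,\nabla X:S=v\cdot S\omega+(v\cdot\omega)(\tr S-2S\omega\cdot\omega),
\]
and so
\[
v\cdot\frac{\omega\tr S-S\omega}{|z|}=2(v\cdot\omega)\frac{\tr S-S\omega\cdot\omega}{|z|}-\nabla X:S .
\]
Both terms on the right have integral $O(1)$.
\end{proof}

The next lemma uses only the positivity of $S$.

\begin{lemma}\label{positive}
We have $\int\Phi\cdot\dv S\le0$.
\end{lemma}

\begin{proof}
Define $\Phi_\varepsilon$ by \eqref{Phi} with the denominator $|z|^2+\varepsilon^2$. Put
\[
\omega=\frac z{(|z|^2+\varepsilon^2)^{1/2}},\qquad\Pi=I-\omega\otimes\omega\ge0,
\]
and write $S=S(x)$, $S'=S(y)$. Integration by parts in $x$ gives
\[
-\int\Phi_\varepsilon\cdot\dv S=\iint\frac{\tr S\tr S'-S:S'-2(S\omega\cdot\omega)\tr S'+2S\omega\cdot S'\omega}{|z|^2+\varepsilon^2}\,dx\,dy .
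\]
After symmetrization in $x$ and $y$ the numerator becomes
\[
\tr(\Pi S)\tr(\Pi S')-\tr(\Pi S\,\Pi S').
\]
This equals $\tr A\tr B-\tr(AB)$ for the positive semidefinite matrices $A=\Pi^{1/2}S\Pi^{1/2}$ and $B=\Pi^{1/2}S'\Pi^{1/2}$, so it is nonnegative. Let $\varepsilon\to0$ and use dominated convergence.
\end{proof}

\begin{lemma}\label{inter}
We have $\big\||D|^{(4-n)/2}\rho\big\|_2\lesssim1$.
\end{lemma}

\begin{proof}
Let $E$ denote the square of this norm. It is finite because $|\xi|^{4-n}$ is locally integrable. By \eqref{sys} and the last two lemmas,
\begin{equation}\label{i1}
-\int\dv\Phi\,\Delta\rho=\int\Phi\cdot\nabla\Delta\rho\le-4\int\Phi\cdot Y\le C .
\end{equation}
Let $\ell(z)=\log|z|$,so that $\Phi_k=\partial_k\ell*\tr S-\sum_j\partial_j\ell*S_{jk}$. Using both identities \eqref{sys} we get
\[
\dv\Phi=\Delta\ell*\big(\rho_W+\tfrac14\Delta\rho\big)+\sum_j\partial_j\ell*(\partial_je-Y_j).
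\]
The last sum contributes $O(1)$ to \eqref{i1}, by \eqref{homog} with $K=\partial_j\ell$. Convolution with $\Delta\ell$ is the operator $c_n|D|^{2-n}$ with $c_n>0$, since $\Delta\ell=(n-2)|z|^{-2}$ for $n\ge3$ and $\Delta\ell=2\pi\delta_0$ for $n=2$. As $|\xi|\le1/2$ on the support of $\hat\rho$, we obtain
\[
\langle|D|^{4-n}\rho,\rho_W\rangle\le C+\tfrac14\langle|D|^{6-n}\rho,\rho\rangle\le C+\tfrac1{16}E .
\]
It remains to check that
\begin{equation}\label{i2}
\langle|D|^{4-n}\rho,\rho_W\rangle\ge\tfrac12E-C(1+E^{1/2}).
\end{equation}
This is trivial if $W=1$. If $n\ge4$, it follows from $\rho_W\ge\rho/2$, because $|D|^{4-n}$ preserves positivity.

Let $n=2$ or $n=3$. The Lipschitz bound for $W$ gives $\|\rho_W-W\rho\|_1\lesssim R^{-1}\|u\|_2^2\le1$, and $|D|^{4-n}\rho=O(1)$ by Lemma \ref{morrey}. So we may replace $\rho_W$ by $W\rho$. For $n=2$,
\[
\int\nabla\rho\cdot\nabla(W\rho)\ge\tfrac12E-MR^{-1}\|\nabla\rho\|_\infty\|\rho\|_1\ge\tfrac12E-C .
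\]
For $n=3$ we have, with a constant $c>0$,
\[
\langle|D|\rho,W\rho\rangle=c\iint\frac{W(x)(\rho(x)-\rho(y))^2+(\rho(x)-\rho(y))(W(x)-W(y))\rho(y)}{|x-y|^4}\,dx\,dy .
\]
The first term is at least $E/2$. Moreover $\int|W(x)-W(y)|^2|x-y|^{-4}dx\lesssim R^{-1}$ and $\|\rho\|_2^2\le\|\rho\|_\infty\|\rho\|_1\lesssim R$. By the Cauchy--Schwarz inequality the second term is $O(E^{1/2})$. This proves \eqref{i2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Since $[u]^2\le\rho\lesssim1$, it is enough to show that $\|\rho\|_{p_n/2}\lesssim1$. For $n\ge4$ we have $p_n/2=2$, and this follows from Lemma \ref{inter} and the support of $\hat\rho$.

For $n=2,3$ we use Hedberg's argument \cite{He}. Put $a=(4-n)/2$ and let $G$ be the Hardy--Littlewood maximal function of $|D|^a\rho$, so that $\|G\|_2\lesssim1$. Write $\rho=\sum_{j\ge0}\rho_j$, where $\rho_j$ is the Littlewood--Paley piece at frequency $2^{-j}$. Then $|\rho_j|\lesssim2^{ja}G$, while \eqref{mor} with $r=2^j$ gives $|\rho_j|\lesssim2^{-j(n-1)}$. Summing the smaller of the two bounds we get
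\[
\rho\lesssim G^{\frac{n-1}{n-1+a}}=G^{\frac{2(n-1)}{n+2}}=G^{4/p_n}.\qedhere
\]
\end{proof}

\section{Spectral cluster estimates}\label{s4}

In this section we prove the upper bounds in Theorem \ref{cluster}. Dilation by $\lambda$ conjugates $\lambda^{-2}\LL$ to the operator
\[
L=\begin{cases}-\Delta\ \text{ on }R\Omega,\quad R=\lambda,&\text{in case (D)},\\
-\Delta+V(x/R),\quad R=\lambda^{1+2/\beta},&\text{in case (V)}.\end{cases}
\]
In both cases $|e^{-tL}u|\le e^{t\Delta}|u|$. We call $p$ \emph{admissible} if $p\ge p_*$ in case (D), and if $p>p_*$ or $p=\infty$ in case (V). We have to show that
\begin{equation}\label{cl}
\|\one_{[1,1+1/R]}(\sqrt L)\|_{2\to p}\lesssim R^{-1/2}\qquad\text{for admissible }p .
\end{equation}
The rest of \eqref{clD} then follows by interpolation with $p=2$.

For bounded $R$, estimate \eqref{cl} follows from the bound for $e^{-L}$, so let $R$ be large. Let $u$ be a real function in the range of the projection, with $\|u\|_2^2\le R$. Put $P=L-1$ and $f=Pu$. Then $\|f\|_2^2\lesssim R^{-1}$ and $\|\nabla u\|_2^2\lesssim R$. It suffices to prove that
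\begin{equation}\label{goal}
\|[u]\|_p\lesssim1 .
\end{equation}
Indeed, $e^Lu$ lies in the range of the same projection, its norm is comparable to that of $u$, and $\|u\|_p\le\|e^\Delta|e^Lu|\|_p\lesssim\|[e^Lu]\|_p$ by \eqref{amal}.

\begin{proof}[Proof of \eqref{goal} in case {\rm(D)}]
Take a finite smooth partition of unity $\{\chi_j\}$ on $\overline\Omega$. We choose it so that, near the support of each $\chi_j$, the domain coincides after a rotation with one of those in Proposition \ref{key}. The functions $u_j=\chi_j(\cdot/R)u$ satisfy
\[
\|Pu_j\|_2\lesssim\|f\|_2+R^{-1}\|\nabla u\|_2+R^{-2}\|u\|_2\lesssim R^{-1/2}.
\]
Apply Proposition \ref{key} with $W=1$ to each of them.
\end{proof}

In case (V) we put $W(x)=1-V(x/R)$, so that $P=-\Delta-W$. We need to control $u$ near the turning set $\{W=0\}$. We shall use repeatedly the identity
\begin{equation}\label{energy}
\|\nabla(\psi v)\|_2^2=\int(W\psi^2+|\nabla\psi|^2)v^2+\int\psi^2vPv,
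\end{equation}
valid for real $v$ in the domain of $L$ and bounded real Lipschitz $\psi$. For smoother potentials, estimates like the next one appear in \cite{KT}. Here homogeneity takes the place of the second derivatives of $V$.

\begin{lemma}\label{turning}
For $k\ge R^{-1/3}$ we have $\int_{\{W\le k^2\}}u^2\lesssim kR$.
\end{lemma}

\begin{proof}
Let $b=\beta/(4+2\beta)$. Apply \eqref{energy} to $u$, with $\psi=1$ on $\{W\le-b/4\}$, $\psi=0$ on $\{W\ge-b/8\}$ and $|\nabla\psi|\lesssim1/R$. This gives $\int_{\{W\le-b/4\}}u^2\lesssim1$. Let $v=\chi(\cdot/R)u$, where the smooth cutoff equals one on $\{|W|\le b/4\}$ and is supported in $\{|W|\le b/2\}$. Then $\|Pv\|_2\lesssim R^{-1/2}$ and $\|v\|_{H^2}\lesssim R^{1/2}$. It is enough to estimate
\[
\mu(k)=\int_{\{W\le k^2\}}v^2 .
\]

Let $A=-i(x\cdot\nabla+n/2)$, so that $e^{isA}v=e^{ns/2}v(e^s\cdot)$. By homogeneity
\[
e^{-isA}Pe^{isA}=-e^{2s}\Delta+e^{-\beta s}(1-W)-1 .
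\]
The derivative of this operator at $s=0$ is $Q=2P-\beta+(2+\beta)W$. Hence, for $|s|\le1$ and with errors measured in $L^2$,
\begin{equation}\label{comm}
[P,e^{isA}]v=se^{isA}Qv+O(s^2R^{1/2}),\qquad[Q,e^{isA}]v=O(|s|R^{1/2}).
\end{equation}
Fix a real Schwartz function $G$ with $G(0)=1$ and $\supp\hat G\subset[-1,1]$. The function $H(t)=\int_0^tG^2$ is bounded, and
\[
H(t)=\frac1{2\pi}\int\widehat{G^2}(s)\,\frac{e^{ist}-1}{is}\,ds .
\]
Let $N\ge R^{2/3}$ and $w=G(A/N)v$. From \eqref{comm} we obtain
\[
\langle i[P,H(A/N)]v,v\rangle=N^{-1}\langle Qw,w\rangle+O(RN^{-2}),\qquad\langle Pw,w\rangle=O(1+R/N).
\]
The left side of the first formula is $O(\|Pv\|_2\|v\|_2)=O(1)$. Since $R$ is large, $w$ is supported in $\{W\le b\}$, where $\beta-(2+\beta)W\ge\beta/2$. As $R/N\le N$, we conclude that
\begin{equation}\label{mourre}
\|G(A/N)v\|_2^2\lesssim N .
\end{equation}

Now let $\psi=\psi_0(W/k^2)$, where $\psi_0$ decreases smoothly from $1$ on $(-\infty,1]$ to $0$ on $[2,\infty)$. Then $|\nabla\psi|\lesssim(k^2R)^{-1}\le k$, and \eqref{energy} gives $\|\nabla(\psi v)\|_2^2\lesssim k^2\mu(2k)+1$. Take $N=KkR$, where $K$ is a large constant. Since $|x|\lesssim R$ on the support of $v$,
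\[
\|(1-G(A/N))\psi v\|_2^2\lesssim N^{-2}\|A\psi v\|_2^2\lesssim K^{-2}\mu(2k)+k^{-2}.
\]
For $|s|\le1/N\le k^2/K$ we have $|\psi(e^{s}x)-\psi(x)|\lesssim K^{-1}\one_{\{W\le4k^2\}}(x)$ on the support of $v$. Hence
\[
\|[G(A/N),\psi]v\|_2^2\lesssim K^{-2}\mu(2k).
\]
Combining these two estimates with \eqref{mourre} and $k^{-2}\le kR$, we get
\[
\mu(k)\le\|\psi v\|_2^2\le CKkR+CK^{-2}\mu(2k),
\]
with $C$ independent of $K$. Choose $K$ so that $CK^{-2}\le1/4$. Iteration, together with the trivial bound $\mu\lesssim R$, gives $\mu(k)\lesssim kR$.
\end{proof}

\begin{proof}[Proof of \eqref{goal} in case {\rm(V)}]
Define the local frequency $k(x)$ by $k(x)^2=\max\{W(x),R^{-2/3}\}$. Its square has Lipschitz constant $O(1/R)$. So we can cover $\R^n$ by balls $B_j=B(x_j,ck_j^2R)$, where $k_j=k(x_j)$, in such a way that the balls $2B_j$ have bounded overlap and $\frac12\le k(x)^2/k_j^2\le2$ on $2B_j$. Let $\{\chi_j\}$ be a partition of unity adapted to the balls $B_j$. Put $v_j=\chi_ju$ and
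\[
a_j^2=\int_{2B_j}\big((k_jR)^{-1}u^2+k_jR\,f^2\big).
\]
By Lemma \ref{turning},
\begin{equation}\label{aj}
\sum_{k\le k_j<2k}a_j^2\lesssim1\qquad\text{for every }k\in[R^{-1/3},1].
\end{equation}

Fix $j$ and drop the index. Since $k^3R\ge1$, identity \eqref{energy} gives $\|\nabla u\|_{L^2(B)}\lesssim k(kR)^{1/2}a$. Therefore
\[
\|v\|_2\lesssim(kR)^{1/2}a,\qquad\|Pv\|_2\lesssim(kR)^{-1/2}a .
\]
Let $\tilde v=v(\cdot/k)$. We claim that
\begin{equation}\label{vt}
\|[\tilde v]\|_p\lesssim k^{n/2-1}a .
\end{equation}
If $k^2\le2R^{-2/3}$, this follows from $\|[\tilde v]\|_p\lesssim\|\tilde v\|_2$. Otherwise $\frac12\le W/k^2\le2$ on $B$. We then apply Proposition \ref{key} on $\R^n$, with $k^3R$ in place of $R$ and with the function $k^{-2}W(\cdot/k)$ truncated to $[1/2,2]$. This is allowed because admissible exponents satisfy $p\ge p_n$.

Let $J=(k^2-\Delta)^{-1}$. Since $W\le2k^2$ on $B$, Kato's inequality gives $|v|\le3k^2J|v|+J|Pv|$. Iterating $n$ times we get
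\[
|v|\lesssim(k^2J)^n|v|+\sum_{i=0}^{n-1}(k^2J)^iJ|Pv| .
\]
The kernel of $(1-\Delta)^{-n}$ is bounded and decays exponentially. So by \eqref{amal} and \eqref{vt} the first term has $L^p$ norm $O(k^{n\kappa-1}a)$. Let $r=2n/(n-2)$, with $r=\infty$ for $n=2$. Then $r\le p$, the operator $k^2J$ is a contraction on $L^r$, and $\|J\|_{2\to r}\lesssim k^{-1}$ by the Sobolev inequality. Using \eqref{amal} once more we find
\[
\|[v_j]\|_p\lesssim\big(k_j^{n\kappa-1}+(k_j^3R)^{-1/2}\big)a_j .
\]
The functions $[v_j]$ have bounded overlap, so $\|[u]\|_p$ is dominated by the $\ell^p$ norm of the right side. For admissible $p<\infty$ we have $n\kappa>1$, and for $p=\infty$ we have $n\kappa\ge1$. In both cases \eqref{aj} shows that this norm is $O(1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

The passage from clusters to multipliers follows \cite{So1,COSY}, and we include it for completeness. By duality we may assume that $p\ge2$. We allow $\supp F\subset[1/4,4]$, normalize $\|F\|_{H^s}=1$, and write $t=\lambda^{-2}$. For bounded $\lambda$ only finitely many eigenfunctions occur in $F(t\LL)$, and they lie in $L^1\cap L^\infty$. So we have to estimate $F(L)$, where $L$ is the rescaled operator of Section \ref{s4} and $R$ is large.

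Suppose first that $p$ is admissible, so that $s>n\kappa>1/2$. Let $B=B(0,2C_0R)$, where $C_0$ is large. We start by showing that the exterior of $B$ is negligible. In case (D) the domain is contained in $B$. In case (V) we may assume that $V(x/R)\ge6$ for $|x|\ge C_0R$. Let $\varphi$ be a normalized eigenfunction of $L$ with eigenvalue at most $4$. Identity \eqref{energy}, applied with bounded truncations of $\psi=\exp((|x|-C_0R)_+)$, gives $\int\psi^2\varphi^2\lesssim1$. Hence $\|\varphi\|_{L^{p'}(B^c)}\lesssim e^{-R}$, while $\|\varphi\|_p\lesssim1$ by the bound for $e^{-L}$. By the Golden--Thompson inequality the number of such eigenvalues is at most $e^4\tr e^{-L}\lesssim\int e^{-V(x/R)}dx\lesssim R^n$. Therefore $\|F(L)\one_{B^c}\|_{p\to p}\lesssim1$.

Now let $m(\tau)=F(\tau^2)$, and take a Littlewood--Paley decomposition $m=\sum m_N$ over $N=1,2,4,\dots$. Each $m_N$ is even, $\supp\hat m_N\subset[-N,N]$, and $\|m_N\|_2\lesssim N^{-s}$. For $|\tau|\notin[1/4,4]$ and every $l$ we have $|m_N(\tau)|\lesssim N^{-l}(1+\tau^2)^{-n}$, and $(1+L)^{-n}$ maps $L^2$ to $L^p$ uniformly in $R$. Divide $[1/4,4]$ into intervals $I$ of length comparable to $1/R$. By \eqref{cl}, used at frequencies comparable to $\lambda$, and by orthogonality in $L^2$,
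\begin{align*}
\|m_N(\sqrt L)\|_{2\to p}^2&\lesssim R^{-1}\sum_I\sup_I|m_N|^2+N^{-2s}\\
&\lesssim\|m_N\|_2^2+R^{-1}\|m_N\|_2\|m_N'\|_2+N^{-2s}\lesssim(1+N/R)N^{-2s}.
\end{align*}
By finite propagation speed, the kernel of $m_N(\sqrt L)$ is supported in $\{|x-y|\le N\}$. We apply H\"older's inequality on cubes of side $N$ if $N\le R$, and on $B$ if $N>R$. This gives
\[
\|m_N(\sqrt L)\one_B\|_{p\to p}\lesssim\min\{N,R\}^{n\kappa}(1+N/R)^{1/2}N^{-s}\lesssim N^{n\kappa-s}.
\]
The sum over $N$ converges, which proves the theorem for admissible $p$.

For $p=2$ the estimate holds whenever $s>1/2$. The function $\alpha_*$ is linear in $1/p$ for $2\le p\le p_*$. So the remaining cases follow by bilinear complex interpolation between $p=2$ and an admissible exponent equal to $p_*$ or sufficiently close to it.\qed

\section{Necessary conditions and proof of Theorem \ref{Riesz}}\label{s6}

We first record the usual transplantation argument \cite{KST}.

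\begin{lemma}\label{transplant}
Let $\LL$ be in class {\rm(D)} or {\rm(V)}. If $n\kappa>\frac12$ and the means $\sigma_\tau^\alpha(\LL)$ are uniformly bounded on $L^p$, then $\alpha>n\kappa-\frac12$. In case {\rm(D)} the exponent in \eqref{clD} cannot be replaced by one smaller than $n\kappa-\frac12$.
\end{lemma}

\begin{proof}
In case (D) assume that $0\in\Omega$. As $R\to\infty$ we have $L\varphi\to-\Delta\varphi$ for all $\varphi\in C_c^\infty(\R^n)$. So the resolvents converge strongly, and $F(L)\to F(-\Delta)$ strongly for every continuous $F$ vanishing at infinity. We may assume that $\alpha>0$, since means of higher order are averages of means of lower order. Then $\sigma_1^\alpha(-\Delta)$ is bounded on $L^p(\R^n)$, and its kernel lies in $L^p\cap L^{p'}$. This kernel oscillates with amplitude $|x|^{-(n+1)/2-\alpha}$, which gives the first assertion.

If \eqref{clD} holds with an exponent $a\ge0$, then orthogonality gives $\|e^{-\LL/\lambda^2}\|_{2\to p}\lesssim\lambda^{a+1/2}$. Since $e^{-L}\to e^\Delta$, this norm is at least $c\lambda^{n\kappa}$.
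\end{proof}

The other branch of the profile comes from waves which travel along a curved edge. Put $d=n-1$. Write $x=(r\cos\theta,r\sin\theta,x'')$, and choose orthonormal linear coordinates $y=(y_1,\dots,y_d)=(y_1,y')$ in the space of $(1-r,x'')$ so that
\[
1-r=d^{-1/2}(y_1+\dots+y_d).
\]
Each $y_i$ is a concave function of $x$, and
\[
\Omega_0=\{y_1>0,\dots,y_d>0\}
\]
is a bounded convex domain. For $n=2$ it is the unit disc. In these coordinates
\begin{equation}\label{polar}
r^{1/2}\Delta\,r^{-1/2}=\Delta_y+r^{-2}\big(\partial_\theta^2+\tfrac14\big).
\end{equation}
For $n=2$ the next lemma is the well known whispering gallery example, see \cite{SmS}. Together with Lemma \ref{transplant} it completes the proof of Theorem \ref{cluster}.

\begin{lemma}
The Dirichlet Laplacian on $\Omega_0$ has normalized eigenfunctions $\varphi$, with eigenvalues $\lambda^2\to\infty$, such that $\|\varphi\|_p\gtrsim\lambda^{2d\kappa/3}$ for all $p\ge2$.
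\end{lemma}

\begin{proof}
Let $\varphi$ be the lowest eigenfunction of the form $e^{im\theta}\varphi_0(y)$. Testing with a bump function on the scale $|y|\sim m^{-2/3}$ gives
\[
m^2\le m^2\int r^{-2}|\varphi|^2\le\lambda^2\le m^2+Cm^{4/3}.
\]
Hence $\int(1-r)|\varphi|^2\lesssim m^{-2/3}$. So half of the mass of $\varphi$ lies in a set of measure $O(m^{-2d/3})$, and H\"older's inequality gives the claim.
\end{proof}

For Bochner--Riesz means, concentration alone is not enough. We shall corrugate the boundary slightly, so that the edge wave is coupled to a wave which is spread over a region of unit size.

In the next two lemmas $\Omega$ is a bounded Lipschitz domain which coincides with $\Omega_0$ in a sector $\{\theta\in I\}$, where $I$ is an open arc, and $\LL$ is its Dirichlet Laplacian. Constants may depend on $\Omega$ and $I$. Fix a nonzero function $0\le\chi_1\in C_c^\infty(I)$. For large $\lambda$ put $z=\lambda^2+i\lambda$ and
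\begin{gather*}
\Lambda=\{x\in\Omega:\ \theta\in\supp\chi_1,\ r>3/4,\ y_1<1/\lambda\},\\
|b|_\Lambda=\|\nabla b\|_{L^2(\Lambda)},\qquad q(a,b)=\int_\Omega(\nabla a\cdot\nabla b-zab).
\end{gather*}
The form $q$ is bilinear. By Poincar\'e's inequality, $\lambda\|b\|_{L^2(\Lambda)}\lesssim|b|_\Lambda$ for $b\in H_0^1(\Omega)$.

\begin{lemma}\label{layer}
If $0\le\mu\le2\lambda$ and $b$ is in the domain of $\LL$, then
\begin{equation}\label{l1}
|b|_\Lambda\lesssim\lambda^{1/2}\big(\|b\|_2+\lambda^{-1}\|(\LL-\mu^2)b\|_2\big).
\end{equation}
If $a\in H_0^1(\Omega)$ and $|q(a,b)|\le|b|_\Lambda$ for all $b\in H_0^1(\Omega)$, then
\begin{equation}\label{l2}
|a|_\Lambda\lesssim\log\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Assume that $b$ is real and that the bracket in \eqref{l1} equals one. Let $B=r^{1/2}\zeta b$, where $\zeta$ is a fixed cutoff supported in $\{\theta\in I,\ r>1/2\}$ and equal to one near $\Lambda$. Then $B\in H^2$, because $\Omega_0$ is convex. By \eqref{polar},
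\[
\partial_{y_1}^2B+(\Delta_{y'}+r^{-2}\partial_\theta^2+\mu^2)B=h,\qquad\lambda\|B\|_2+\|\nabla B\|_2+\|h\|_2\lesssim\lambda .
\]
Consider the following functions of $y_1$, where we integrate in $y'$ and $\theta$:
\[
N=\int B^2,\quad G=\int|\partial_{y_1}B|^2,\quad E=G+\mu^2N-\int\big(|\nabla_{y'}B|^2+r^{-2}|\partial_\theta B|^2\big).
\]
The equation gives
\[
E'=\int\big(2h\,\partial_{y_1}B-\partial_{y_1}(r^{-2})|\partial_\theta B|^2\big),\qquad N''=4G-2E+2\int hB .
\]
The first formula shows that $|E|\lesssim\lambda^2$. Multiply the second by $\omega=(1+\lambda y_1)^{-2}$ and integrate. Since $N(0)=N'(0)=0$, we get
\[
4\int\omega G-6\lambda^2\int\omega^2N=O(\lambda).
\]
Hardy's inequality gives $\lambda^2\int\omega^2N\le\frac49\int\omega G$. Hence $\int\omega G+\lambda^2\int\omega^2N\lesssim\lambda$. The definition of $E$ now controls the tangential derivatives of $B$ for $y_1<1/\lambda$, and \eqref{l1} follows.

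To prove \eqref{l2}, write $a=\sum_{0\le j\le2\lambda}a_j+a_\infty$, where $a_j=\one_{[j,j+1)}(\sqrt\LL)a$. Taking $b=\overline{(\LL-z)a_j}$ and using \eqref{l1}, we get $\|(\LL-z)a_j\|_2\lesssim\lambda^{1/2}$. So $\|a_j\|_2\lesssim\lambda^{-1/2}(1+|j-\lambda|)^{-1}$, and \eqref{l1} gives $|a_j|_\Lambda\lesssim(1+|j-\lambda|)^{-1}$. Taking $b=\overline{a_\infty}$ gives $\|\nabla a_\infty\|_2\lesssim1$. It remains to sum over $j$.
\end{proof}

\begin{lemma}\label{grating}
Let $n\le4$. There are arbitrarily large $\lambda$ for which the following holds, with $\delta=(\log\lambda)^{-2}$. There is a smooth vector field $X$, supported in the sector $\{\theta\in I\}$, with $\|X\|_{C^1}\lesssim1$. There are also functions $\tilde f,\tilde g$ on the domain $(\mathrm{id}+\delta X)\Omega$, supported in the same sector, such that for all $p\ge2$
\[
\|\tilde f\|_p\lesssim\lambda,\qquad\|\tilde g\|_{p'}\lesssim\lambda^{1-2d\kappa/3},\qquad\Big|\int\tilde g\,(\tilde\LL-z)^{-1}\tilde f\Big|\gtrsim\delta\lambda .
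\]
Here $\tilde\LL$ is the Dirichlet Laplacian on $(\mathrm{id}+\delta X)\Omega$.
\end{lemma}

\begin{proof}
\emph{Step 1: the edge wave.} Let $-a_0$ be the largest zero of the Airy function. For a large integer $m$ define $w$ and $\lambda$ by
\[
w^{-3}=2d^{-1/2}m^2,\qquad\lambda^2=m^2+da_0w^{-2}.
\]
Then $\lambda\sim m$ and $w\sim\lambda^{-2/3}$. Let $\chi(y)$ be a cutoff which is supported in $\{|y|<1/4\}$ and equals one near $0$. Put
\[
v=r^{-1/2}\chi(y)\chi_1(\theta)e^{im\theta}\prod_{i=1}^dw^{-1/2}\Ai(y_i/w-a_0),\qquad g=(\LL-z)v .
\]
Each factor of the product is a dilate of the first odd eigenfunction of $-\frac{d^2}{dx^2}+|x|$. Since $m^2r^{-2}=m^2+w^{-3}\sum y_i+O(m^2|y|^2)$, formula \eqref{polar} and the Airy equation give $|g|\lesssim\lambda w^{-d/2}e^{-|y|/w}$. Hence
\[
\|v\|_2\lesssim1,\qquad\|g\|_{p'}\lesssim\lambda w^{d\kappa}.
\]

\emph{Step 2: the spread wave.} Put $u=r^{-1/2}\chi(y)\chi_1(\theta)U(y)$ and $f=(\LL-z)u$, where $U$ is the following solution of $(\Delta_y+z)U=0$, which is odd in each variable. For $d=1$ let $U=\sin(\sqrt z\,y)$. For $d=2,3$ let $y_0=w(1,K,\dots,K)$, where $K$ is a large constant, and let
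\[
U(y)=\sum_{\epsilon\in\{\pm1\}^d}\epsilon_1\cdots\epsilon_d\,J(y-\epsilon y_0),\qquad J(y)=\lambda^{\frac{d-1}2}\int_{S^{d-1}}e^{i\sqrt z\,y\cdot\omega}\,d\omega .
\]
Here $\epsilon y_0$ is the coordinatewise product. Since $\sqrt z=\lambda+O(1)$, the asymptotics of Bessel functions give, for $|y|\le1$,
\[
|\nabla^kJ(y)|\lesssim\lambda^k(\lambda^{-1}+|y|)^{-(d-1)/2}.
\]
Thus $|U|\lesssim\lambda$ on $\supp\chi$, because $d\le3$, and $|\nabla U|\lesssim\lambda$ on $\supp\nabla\chi$. By \eqref{polar},
\[
\|u\|_2\lesssim1,\qquad\|f\|_\infty\lesssim\lambda .
\]
It follows from \eqref{l1} that $|u|_\Lambda+|v|_\Lambda\lesssim\lambda^{1/2}$. Repeated integration by parts in $\theta$ shows that $\int ug=O(1)$.

\emph{Step 3: the corrugation.} For $|y'-y_0'|<w$ put
\[
h(y')=\lambda^{-1}w^{(d-1)/2}\operatorname{Re}\partial_{y_1}U(0,y').
\]
Then $|h|\lesssim1$ and $|\nabla h|\lesssim\lambda$. Let $d=2$ or $3$, and put $\varrho=|(0,y')-y_0|\sim w$. The two terms of $U$ with $\epsilon_2=\dots=\epsilon_d=1$ contribute
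\[
c\,(w/\varrho)^{(d+1)/2}\cos(\lambda\varrho+c')+o(1),\qquad c\ne0,
\]
to $h$, and the other terms contribute $O(K^{-1/2})$. Since $\lambda w\to\infty$, we can fix $K$ so that the mean of $h^2$ over $\{|y'-y_0'|<w/2\}$ is bounded below. Take $0\le\eta\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$, and set
\[
X=\lambda^{-1}\chi_1(\theta)\cos(m\theta)\,\eta(\lambda y_1)\,\eta(|y'-y_0'|/w)\,h(y')\,\partial_{y_1}.
\]
For $d=1$ there is no variable $y'$, and we omit the two factors which contain it. In all cases $\|X\|_{C^1}\lesssim1$, $|X|\lesssim\lambda^{-1}$, and $X$ vanishes in $\Omega\setminus\Lambda$.

Let $q_\delta$ be the form of $\tilde\LL-z$, pulled back to $\Omega$ by $\Psi=\mathrm{id}+\delta X$. The change of variables gives
\begin{equation}\label{qd}
q_\delta(a,b)=q(a,b)+\delta\dot q(a,b)+O(\delta^2|a|_\Lambda|b|_\Lambda),\qquad|\dot q(a,b)|\lesssim|a|_\Lambda|b|_\Lambda,
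\end{equation}
where
\[
\dot q(a,b)=\int_\Omega\big((\nabla a\cdot\nabla b-zab)\dv X-\nabla a\cdot(\nabla X+\nabla X^T)\nabla b\big).
\]
Integration by parts gives Hadamard's formula
\[
\dot q(u,v)=-\int_{\partial\Omega}(X\cdot\nu)\,\partial_\nu u\,\partial_\nu v\,dS-\int_\Omega(f\,X\cdot\nabla v+g\,X\cdot\nabla u).
\]
The last integral is $O(\lambda^{1/2})$. Since $dS=r\,d\theta\,dy'$, the boundary integral is, up to sign, the product of
\[
\lambda^{-1}\Ai'(-a_0)\int\chi_1^3\cos(m\theta)e^{im\theta}d\theta
\]
and
\[
w^{-d/2-1}\int\eta(|y'-y_0'|/w)\,h(y')\,\partial_{y_1}U(0,y')\prod_{i\ge2}\Ai(y_i/w-a_0)\,dy' .
\]
The first factor has modulus comparable to $\lambda^{-1}$. In the second, the Airy functions are bounded below by a positive constant, so its real part is at least $c\,w^{-d/2-1}\lambda w^{(d-1)/2}\sim\lambda^2$. For $d=1$ the second factor is simply $w^{-3/2}\sqrt z$. Hence
\begin{equation}\label{coupling}
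|\dot q(u,v)|\gtrsim\lambda .
\end{equation}

\emph{Step 4: the perturbed resolvent.} Put
\[
\tilde f=(f/\det\Psi')\circ\Psi^{-1},\quad\tilde g=(g/\det\Psi')\circ\Psi^{-1},\quad u_\delta=\big((\tilde\LL-z)^{-1}\tilde f\big)\circ\Psi .
\]
The functions $\tilde f$ and $\tilde g$ satisfy the required bounds, and the integral in the statement equals $\int u_\delta g$. For every $b\in H_0^1(\Omega)$ we have $q_\delta(u_\delta,b)=\int fb=q(u,b)$, that is,
\[
q(u_\delta-u,b)=-(q_\delta-q)(u_\delta,b).
\]
By \eqref{qd} and \eqref{l2}, $|u_\delta-u|_\Lambda\lesssim\delta\log\lambda\,|u_\delta|_\Lambda$. As $\delta\log\lambda\to0$, it follows that $|u_\delta-u|_\Lambda\lesssim\lambda^{1/2}\delta\log\lambda$. Now take $b=v$. We obtain
\[
\int u_\delta g=\int ug+q(u_\delta-u,v)=-\delta\dot q(u,v)+O(1+\lambda\delta^2\log\lambda),
\]
and the lemma follows from \eqref{coupling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Riesz}]
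Write $(1-t)_+^\alpha=F_1(t)+F_2(t)$ on $[0,\infty)$, with $F_1\in C_c^\infty(\R)$ and $\supp F_2\subset[1/2,1]$. The operators $F_1(\LL/\tau)$ are uniformly bounded on every $L^p$, by the Gaussian bounds \cite{DOS}. Since $F_2\in H^s$ for $s<\alpha+\frac12$, Theorem \ref{main} gives (1). Part (2) follows from (1) and Lemma \ref{transplant}.

To prove (3), choose disjoint open arcs $I_1,I_2,\dots$. Starting from $\Omega_0$, apply Lemma \ref{grating} successively in these sectors. This produces numbers $\lambda_j,z_j,\delta_j$, fields $X_j$, and functions $\tilde f_j,\tilde g_j$. We take $\lambda_j$ so large that $\|\delta_jX_j\|_{C^1}\le10^{-j}$ and that the constants of the $j$th step are absorbed by one factor of $\log\lambda_j$.

A deformation which is small in $C^1$ changes the pulled back form by a small amount in norm on $H_0^1$. So if the $\lambda_j$ grow fast enough, all the later deformations together change the $j$th integral by at most half of its modulus. The map $\mathrm{id}+\sum\delta_jX_j$ is a $C^1$ diffeomorphism of $\R^n$. The image of $\Omega_0$ is therefore a Lipschitz domain, and it is of class $C^1$ if $n=2$. Its Dirichlet Laplacian satisfies
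\begin{equation}\label{res}
\|(\LL-z_j)^{-1}\|_{p\to p}\ge\lambda_j^{2d\kappa/3-1}(\log\lambda_j)^{-3}\qquad\text{for all }j\text{ and all }p\ge2 .
\end{equation}
On the other hand, the beta integral gives
\[
(\LL-z)^{-1}=(\alpha+1)\int_0^\infty\frac{\tau^\alpha}{(\tau-z)^{\alpha+2}}\,\sigma_\tau^\alpha(\LL)\,d\tau ;
\]
see \cite{HS} for a systematic study of the relation between the two families. If the means are uniformly bounded on $L^p$, this yields $\|(\LL-z_j)^{-1}\|_{p\to p}\lesssim\lambda_j^{\alpha-1}$. By \eqref{res}, $\alpha\ge\frac23(n-1)\kappa$. Together with Lemma \ref{transplant}, part (1) and duality, this proves (3).
\end{proof}

\section{Concluding remarks}

The constant in \eqref{clD} depends only on the Lipschitz character of the domain. For smooth domains the estimate is therefore independent of the curvature of the boundary. The case $n=3$, $p=5$ of Proposition \ref{SS} is the spectral input in the work of Burq, Lebeau and Planchon \cite{BLP} on the energy critical wave equation. That input is now available on all bounded Lipschitz domains.

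In dimensions $n\ge5$ there remains a gap. The domain $\Omega_0$ shows that the cluster estimate with exponent $n\kappa-\frac12$ fails for $p<2(n+2)/(n-1)$, while our proof requires $p\ge4$. The interaction estimate is quadratic in $u^2$, and it seems that closing the gap would require an estimate of a different degree.

The Dirichlet condition is used in an essential way in Lemma \ref{rellich}, where it makes the force exerted by the boundary point inwards. We leave open the Neumann problem, as well as the boundedness of the means at the order $\alpha=\alpha_*(p)$ for $2<p<p_*$. Finally, the domain in Theorem \ref{Riesz}(3) is not convex, and it would be interesting to know whether the same profile occurs for a convex domain.

\end{document}
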